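\documentclass[reqno,11pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\plus}{{\pmb +}}
\newcommand{\minus}{{\pmb -}}
\newcommand{\tv}{{\textsc{tv}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cut}{Cut}
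\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Almost-linear mixing from random ground states]{Almost-linear mixing of low-temperature Ising dynamics\\ from random ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Below the critical temperature, the Ising Glauber dynamics on a $d$-dimensional torus with $N$ vertices is exponentially slow from a worst-case start. Gheissari and Sinclair showed that, from an even mixture of the two ground states, it mixes in quasi-polynomial time when $d\ge3$. They asked whether this can be improved to a polynomial, or even to $N^{1+o(1)}$.

We prove the bound $N^{1+o(1)}$ in every dimension $d\ge 3$ and at every temperature below the critical one. At sufficiently low temperatures we improve it to $N\,\mathrm{polylog}(N)$. The latter bound follows from a second result: at these temperatures the worst-case mixing time of a box with plus boundary condition is polynomial, in every dimension. The proofs rest on one principle. A bottleneck for the plus boundary condition must also be a bottleneck for every lower boundary condition, and this is impossible if droplets and interfaces can be translated at low cost, one spin at a time.
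\end{abstract}

\maketitle

\section{Introduction}

At low temperatures a local Markov chain for a spin system takes exponentially long to pass from one phase to another. One may hope to avoid this passage by choosing a phase at random and starting the chain in its ground state. The chain then only has to equilibrate inside that phase. In this paper we show that, for the Ising model in three or more dimensions, it does so in almost linear time.

The Ising model on a finite graph $G=(V,E)$ at inverse temperature $\beta$ is the distribution
\[
\pi(\sigma)\propto \exp(-\beta|\Cut(\sigma)|),\qquad \sigma\in\{\pm1\}^V,
\]
where $\Cut(\sigma)$ is the set of edges whose endpoints have different spins. A step of the Glauber dynamics resamples the spin of a uniformly random vertex from its conditional law. We take $G=(\Z/n\Z)^d$, put $N=n^d$, and write $\beta_c(d)$ for the critical point. Let $\nu^{\pm}$ be the distribution giving mass $\frac12$ to each of the all-plus and all-minus configurations $\plus$ and $\minus$.

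Gheissari and Sinclair~\cite{GS} proved that for all $\beta>\beta_c(d)$ the mixing time from $\nu^\pm$ is $N^{1+o(1)}$ when $d=2$ and quasi-polynomial when $d\ge3$. For $d=2$, their argument and a recent theorem of Ganguly and Gheissari~\cite{GG} together give $N\,\mathrm{polylog}(N)$. For $d\ge3$, the proof in~\cite{GS} gives $\exp(O((\log N)^{d-1}))$, and a remark there improves this to $\exp(O((\log N)^{d-2}\log\log N))$ for large $\beta$. We know of no earlier polynomial bound for any $d\ge3$ and $\beta_c(d)<\beta<\infty$. Our main result answers the first question in~\cite[Section 1.4]{GS}.

\begin{theorem}\label{thm:main}
Fix $d\ge3$, $\beta>\beta_c(d)$ and $A>0$. For all large $n$, the Glauber dynamics on $(\Z/n\Z)^d$ initialized from $\nu^\pm$ is within total variation distance $N^{-A}$ of $\pi$ after
\begin{itemize}
\item $N\exp\big(C(\log N)^{d/(d+1)}(\log\log N)^d\big)=N^{1+o(1)}$ steps, where $C=C(\beta,d,A)$;
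\item $N(\log N)^{C_d}$ steps if $\beta\ge\beta_0(d)$, where $C_d$ and $\beta_0(d)$ depend only on $d$.
\end{itemize}
\end{theorem}

\subsection{Proof approach}
As in~\cite{GS}, the problem reduces to one on a box $\Lambda_m=[-m,m]^d\cap\Z^d$ with plus boundary condition, where $m=O(\log N)$. Let $\mu_{\Lambda_m}$ be the Gibbs distribution on this box. Let $X^\plus_{\Lambda_m,t}$ be its continuous-time Glauber dynamics, in which each vertex is updated at rate one, started from $\plus$. We prove two estimates at this scale.

\begin{theorem}\label{thm:gap}
For every $d\ge2$ there are $\beta_0(d)$ and $C_d$ such that, for every $\beta\ge\beta_0(d)$ and all $m\ge m_0(\beta,d)$, the Glauber dynamics on $\Lambda_m$ with plus boundary condition has inverse spectral gap and worst-case mixing time at most $m^{C_d}$.
\end{theorem}

\begin{theorem}\label{thm:local}
Fix $d\ge3$ and $\beta>\beta_c(d)$, and let $H_m=m^{d/(d+1)}(\log m)^d$. There is a constant $C$ such that, for all large $m$,
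\[
\|\PP(X^\plus_{\Lambda_m,t}\in\cdot)-\mu_{\Lambda_m}\|_\tv\le 3e^{-m/2}\qquad\text{for all } t\ge e^{CH_m}.
\]
\end{theorem}

If either theorem failed, there would be an increasing function $g$, far from constant, that is almost harmonic for the dynamics with plus boundary condition. We call such a function \emph{slow}. By monotonicity, a slow function has small Dirichlet form under \emph{every} boundary condition and every non-positive field. We may therefore test $g$ against measures that have a translation symmetry, which the box itself lacks.

For Theorem~\ref{thm:gap} we use an interface on a helical quotient of $\Z^d$, whose translates sweep the box from one phase to the other. We show that a typical configuration can be carried to a typical configuration of the next translate by single flips, with polynomial congestion. A slow function therefore cannot distinguish the two phases. The only information needed about the interface is a Peierls inequality, which we obtain by sorting all translates of an event. No cluster expansion is used.

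For Theorem~\ref{thm:local} we use the infinite-volume plus measure. Informally, the obstacle is a minus droplet of probability at least $e^{-O(m)}$, and hence of surface area $O(m)$. Translating it by one unit changes the phase of only $O(m)$ sites, and a set of that size has cutwidth $o(m)$. The droplet can thus leave the box at cost $e^{o(m)}$, and we never have to understand how it shrinks.

\subsection{Convergence to equilibrium in a pure phase}
Let $X^\plus_{\Z^d,t}$ be the dynamics on $\Z^d$ started from $\plus$, and let $\mu$ be the infinite-volume plus measure. For $d\ge3$, the rate of convergence proved in~\cite{GS} is $\exp(-c(\log t)^{1/(d-1)})$, which is slower than every power of $t$. We obtain a rate faster than every power of $t$, and a stretched exponential rate for large $\beta$.

\begin{corollary}\label{cor:infinite}
Fix $d\ge3$ and $\beta>\beta_c(d)$. There is $c>0$ such that, for every local function $F$ and all large $t$,
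\[
\big|\E[F(X^\plus_{\Z^d,t})]-\mu[F]\big|\le C_F\exp\Big(-\frac{c(\log t)^{1+1/d}}{(\log\log t)^{d+1}}\Big).
\]
If $\beta\ge\beta_0(d)$, the right-hand side can be replaced by $C_F\exp(-t^{c})$.
\end{corollary}

\subsection{Possible extensions}
One expects the bound $N\,\mathrm{polylog}(N)$, and polynomial mixing with plus boundary condition, for all $\beta>\beta_c(d)$. We do not prove this when $d\ge3$ and $\beta<\beta_0(d)$. Our proof of Theorem~\ref{thm:gap} uses the rigidity of interfaces, which is believed to fail near the critical point when $d=3$. We also do not obtain the exponent $2$ predicted by the Lifshitz law in Theorem~\ref{thm:gap}, nor the sharp power of $\log N$ in Theorem~\ref{thm:main}.

\subsection{Related work}
For $d=2$, the mixing time with plus boundary condition was reduced in~\cite{Mar,MT,LMST} to a quasi-polynomial, and in~\cite{GG} to a polynomial for all $\beta>\beta_c(2)$. For $d\ge3$, polynomial bounds were known at zero temperature~\cite{CMST,Lac}. At low positive temperatures the best bound we know of is $\exp(O(m^{d-2}\log m))$; see~\cite[Section 3.3]{GS} and also~\cite{Sug}. Mixing within a phase on $\Z^2$ and on random graphs, from more general initializations, is studied in~\cite{GSly,GSS,PS}.

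Several of our tools have antecedents. Removing a droplet by means of auxiliary mixed boundary conditions goes back to~\cite{Mar,MT}. That only \emph{typical} interfaces need to be controlled is a key point of~\cite{GG}, where it is proved by censoring; slow functions are our substitute for that step. Changing a domain one vertex at a time, as in Lemma~\ref{lem:pin}, is also done in~\cite{EEGP,GG}. Swapping clusters between two samples is a method of~\cite{vdB,CMR,She}, and using the second sample to encode a path is the technique of~\cite{JS}. The coarse graining is Pisztora's~\cite{Pis}. Rigidity of interfaces was proved by other means in~\cite{Dob,vB,SV}. Sorting the translates of a configuration is familiar, for ground states, from Aubry--Mather theory.

\par\medskip\noindent{\bf Outline of paper.}
Section~\ref{sec:prelim} collects notation and quoted results. Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:infinite} from the two local estimates. Section~\ref{sec:slow} treats slow functions. Theorem~\ref{thm:gap} is proved in Section~\ref{sec:gap} and Theorem~\ref{thm:local} in Section~\ref{sec:local}.

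\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Underlying geometry}
We write $o$ for the origin, $e(S,S')$ for the number of edges between $S$ and $S'$, and $\partial_eW$ for the edge boundary of $W$. Let $S$ be an initial segment of a finite set $W\subset\Z^d$ in the lexicographic order. Each axis-parallel line meeting $W$ contains at most one edge between $S$ and $W\setminus S$, and at least two edges of $\partial_eW$. Hence
\begin{equation}\label{eq:lex}
e(S,W\setminus S)\le \tfrac12|\partial_eW|.
\end{equation}

\begin{lemma}\label{lem:cutwidth}
Every finite $W\subset\Z^d$ has an ordering all of whose initial segments $S$ satisfy $e(S,W\setminus S)\le C_d|W|^{1-1/d}$.
\end{lemma}
\begin{proof}
Tile $\Z^d$ by cubes of side $j=\lceil|W|^{1/d}\rceil$. By averaging, we may place the tiling so that at most $d|W|/j$ edges of $W$ join different cubes. List $W$ cube by cube, lexicographically in each. By~\eqref{eq:lex} applied to the current cube, $e(S,W\setminus S)\le d|W|/j+dj^{d-1}$.
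\end{proof}

\subsection{The Ising model}
For finite $U\subset\Z^d$, let $\mu_U$ be the Ising measure with all spins outside $U$ fixed to $+1$. These measures decrease stochastically to $\mu=\mu_{\Z^d}$ as $U$ grows. Let $\phi$ be the infinite-volume random-cluster measure with $q=2$ and $p=1-e^{-\beta}$. In the Edwards--Sokal coupling, one samples $\mu$ by drawing $\omega\sim\phi$, coloring its infinite cluster $+1$, and giving the finite clusters independent uniform signs. On the torus, $\widehat\pi$ denotes $\pi$ conditioned on $\sum_v\sigma_v\ge0$.

We quote the following results, valid for $d\ge3$ and $\beta>\beta_c(d)$. Diameters are in the $\ell_\infty$ metric.
\begin{enumerate}
\item[(F1)] For $m<n/2$, we have $|\mu_{\Lambda_m}(\sigma_o=+1)-\widehat\pi(\sigma_o=+1)|\le Ce^{-m/C}$ \cite[Theorem 1.4]{GS}. Also $\pi(|\sum_v\sigma_v|\le1)\le Ce^{-n^{d-1}/C}$ \cite{Pis,Bod}.
\item[(F2)] We have $0\le\Cov_\mu(\sigma_x,\sigma_y)\le e^{-\|x-y\|/C}$ \cite[Theorem 1.1]{DGR}. By the GHS inequality, the same bound holds for every $\mu_U$.
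\item[(F3)] If the event $E$ depends on the edges of $\Lambda_k$ and $E'$ on the edges outside $\Lambda_{2k}$, then $\phi(E\cap E')\le2\phi(E)\phi(E')$ \cite[Corollary 1.4]{DGR}.
\item[(F4)] With $\phi$-probability at least $1-Ce^{-k/C}$, the restriction of $\omega$ to $\Lambda_k$ has a cluster meeting all $2d$ faces, and all its other clusters have diameter less than $k/10$ (\cite[Theorem 3.1]{Pis} with~\cite{Bod}). The probability that $o$ lies in a finite cluster of diameter at least $k$ is at most $Ce^{-k/C}$ (see~\cite[Section 1.2]{DGR}).
\end{enumerate}

We also use an extension of the Ahlswede--Daykin inequality. Given configurations $\sigma^1,\dots,\sigma^q$, let $\sigma^{(1)}\ge\dots\ge\sigma^{(q)}$ be obtained by \emph{sorting} the $q$ spins at each site.

\begin{theorem}[\cite{RS,AK}]\label{thm:sort}
Let $V$ be finite and let $f_1,\dots,f_q,g_1,\dots,g_q$ be non-negative functions on $\{\pm1\}^V$. If $\prod_jf_j(\sigma^j)\le\prod_jg_j(\sigma^{(j)})$ for all $\sigma^1,\dots,\sigma^q$, then $\prod_j\sum_\sigma f_j(\sigma)\le\prod_j\sum_\sigma g_j(\sigma)$.
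\end{theorem}

\subsection{Markov chains and monotonicity}
Write $\Lambda=\Lambda_m$. For $g:\{\pm1\}^\Lambda\to\mathbb R$, let $\nabla_vg(\sigma)$ be the value of $g$ with $\sigma_v$ set to $+1$, minus its value with $\sigma_v$ set to $-1$. Let $\nu$ be a distribution on the spins of any vertex set containing $\Lambda$, and let $p_v^\nu$ be the conditional probability that $\sigma_v=+1$ given all other spins. Define
\[
\cL_\nu g=\sum_{v\in\Lambda}\big(p^\nu_v-\one\{\sigma_v=+1\}\big)\nabla_vg,\qquad
\cE_\nu(f,g)=\sum_{v\in\Lambda}\nu\big[p_v^\nu(1-p_v^\nu)\nabla_vf\,\nabla_vg\big].
\]
Then $\cE_\nu(f,g)=-\nu[f\cL_\nu g]$. We write $\cE_\nu(g)=\cE_\nu(g,g)$, and we drop $\nu$ from the notation when $\nu=\mu_\Lambda$. Thus $\cL$ generates the dynamics with plus boundary condition. The dynamics can be coupled monotonically in the initialization and the boundary condition; in particular, $e^{t\cL}$ preserves increasing functions.

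\subsection{Swapping two configurations}\label{subsec:swap}
For configurations $\eta,\eta'$, let $D=\{x:\eta_x\ne\eta'_x\}$. To \emph{swap on $S$} is to exchange $\eta_x$ and $\eta'_x$ for all $x\in S$. The new pair $(\zeta,\zeta')$ has the same set $D$, and an edge-by-edge check gives
\begin{equation}\label{eq:swap}
|\Cut(\zeta)|+|\Cut(\zeta')|\le|\Cut(\eta)|+|\Cut(\eta')|+2e(D\cap S,D\setminus S).
\end{equation}

Now let $\eta,\eta'$ be independent samples of $\mu_U$, where $U$ is finite or $U=\Z^d$. Mark each edge independently with probability $1-e^{-2\beta}$. An edge $xy$ is \emph{active} if it is marked and $\eta_x=\eta_y\ne\eta'_x=\eta'_y$. Let $\alpha$ be the set of active edges, and call the components of $(D,\alpha)$ \emph{swap clusters}.

The possible triples $(\eta,\eta',\alpha)$ are those in which $\eta$ is constant on every swap cluster. The weight of a triple is a product over edges. An edge inside $D$ contributes $1-e^{-2\beta}$ if it is active and $e^{-2\beta}$ otherwise. An edge with one endpoint in $D$ contributes $e^{-\beta}$. The remaining edges do not involve spins in $D$. For $U=\Z^d$ this description holds in any finite box, conditionally on the outside. Consequently, swapping on a finite union of swap clusters, selected as a function of $(D,\alpha)$, preserves the law of the triple.

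For finite $U$ it follows that $x$ and $y$ lie in the same swap cluster with probability $\frac14\E[(\eta_x-\eta'_x)(\eta_y-\eta'_y)]=\frac12\Cov_{\mu_U}(\sigma_x,\sigma_y)$. By (F2),
\begin{equation}\label{eq:tail}
\PP(v\text{ lies in a swap cluster not contained in }v+\Lambda_r)\le Ce^{-r/C}.
\end{equation}
The event is local, so the bound also holds for $U=\Z^d$.

\subsection{Notational disclaimers}
Constants $C$ may depend on $\beta$ and $d$, while constants $C_d$ depend only on $d$. Both may change between occurrences. We always take $m$ large in terms of $\beta$ and $d$, so that $C\le m$ for any such $C$.

\section{Mixing from random initializations given the local estimates}\label{sec:reduction}

Let $T_m=e^{CH_m}$ in general, and $T_m=m^{C_d}$ if $\beta\ge\beta_0(d)$. Theorems~\ref{thm:gap} and~\ref{thm:local} give
\begin{equation}\label{eq:localinput}
\PP(X^\plus_{\Lambda_m,t}(o)=+1)\le\mu_{\Lambda_m}(\sigma_o=+1)+3e^{-m/2}\qquad\text{for } t\ge T_m.
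\end{equation}
The deductions in this section follow~\cite[Section 3]{GS}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:gap} and~\ref{thm:local}}]
Let $m=\lceil K\log N\rceil$ for a large constant $K$, and put $t=T_m$ and $j=\lceil2Nt\rceil$. Let $Y$ and $Z$ be the discrete-time chains on the torus started from $\widehat\pi$ and $\plus$, coupled so that $Y\le Z$. Until its magnetization is at most $1$, the chain $Y$ agrees with the chain that rejects moves to negative magnetization, and the latter is stationary. By (F1), the law of $Y_j$ is therefore within $Cje^{-n^{d-1}/C}$ of $\widehat\pi$.

The probability $\PP(Z_i(v)=+1)$ is non-increasing in $i$, and a Poisson variable of mean $Nt$ exceeds $j$ with probability at most $e^{-Nt/3}$. By monotonicity,~\eqref{eq:localinput} and (F1),
\[
\PP(Z_j(v)=+1)\le\PP(X^\plus_{\Lambda_m,t}(o)=+1)+e^{-Nt/3}\le\PP(Y_j(v)=+1)+Ce^{-m/C}.
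\]
Summing over $v$ gives $\PP(Y_j\ne Z_j)\le CNe^{-m/C}$. For large $K$, the law of $Z_j$ is thus within $\frac12N^{-A}$ of $\widehat\pi$. The symmetric statement holds from $\minus$. Finally, by (F1), $\pi$ is within $Ce^{-n^{d-1}/C}$ of the average of $\widehat\pi$ and its spin flip.
\end{proof}

For finite $U$, $v\in U$ and increasing $g$, the FKG inequality and $\mu_U(\sigma_v=+1)\ge\frac12$ give
\begin{equation}\label{eq:onepin}
0\le\mu_{U\setminus\{v\}}[g]-\mu_U[g]=\frac{\Cov_{\mu_U}(g,\sigma_v)}{2\mu_U(\sigma_v=+1)}\le\Cov_{\mu_U}(g,\sigma_v).
\end{equation}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:infinite} assuming Theorems~\ref{thm:gap} and~\ref{thm:local}}]
Remove the outer boundary of $\Lambda_m$ from a large box $U$, one site at a time. By~\eqref{eq:onepin} and (F2), letting $U\uparrow\Z^d$, we get $\mu_{\Lambda_m}[\sigma_o]-\mu[\sigma_o]\le Ce^{-m/C}$. Hence $\PP(X^\plus_{\Z^d,t}(v)=+1)-\mu(\sigma_v=+1)\le Ce^{-m/C}$ for all $v$ and $t\ge T_m$. Since $X^\plus_{\Z^d,t}$ stochastically dominates $\mu$, a union bound over the support of $F$ gives an error of at most $C_Fe^{-m/C}$. Now take the largest $m$ with $T_m\le t$.
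\end{proof}

\section{Slow functions}\label{sec:slow}

\begin{definition}
A function $g:\{\pm1\}^\Lambda\to[0,1]$ is \emph{$\lambda$-slow} if it is increasing and $|\cL g|\le\lambda$ everywhere. A measure $\nu$ is \emph{low} if $p^\nu_v\le p_v$ holds $\nu$-almost surely for every $v\in\Lambda$, and \emph{high} if the reverse inequalities hold.
\end{definition}

For example, $\mu_U$ is low when $U\supset\Lambda$. It is high when $U$ avoids the outer boundary of $\Lambda$.

\begin{lemma}\label{lem:compare}
Let $g$ be $\lambda$-slow. If $\nu$ is low or high, then $\cE_\nu(g)\le\lambda$. If $\nu$ is low and $a\le1$, then $\cE_\nu((a-g)_+)\le\lambda\,\nu(g<a)$.
\end{lemma}
\begin{proof}
If $\nu$ is low, then $\cL_\nu g\le\cL g\le\lambda$, because $\nabla_vg\ge0$. For $w=(a-g)_+$ we obtain
\[
\cE_\nu(w)\le\cE_\nu(w,-g)=\nu[w\,\cL_\nu g]\le\lambda\,\nu(g<a).
\]
Taking $a=1$ gives $\cE_\nu(g)\le\lambda$. If $\nu$ is high, then $\cL_\nu g\ge-\lambda$, so $\cE_\nu(g)=-\nu[g\cL_\nu g]\le\lambda$.
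\end{proof}

The next lemma says that a slow function cannot distinguish $\plus$ from the plus phase.

\begin{lemma}\label{lem:pin}
Let $g$ be $\lambda$-slow. Then $\mu_\Lambda[g]\ge\mu[g]\ge g(\plus)-\frac1{100}$ in each of the following cases:
\begin{enumerate}
\item[(i)] $d\ge2$, $\beta\ge\beta_0(d)$ and $\lambda\le m^{-C_d}$;
\item[(ii)] $d\ge3$, $\beta>\beta_c(d)$ and $\lambda\le\exp(-C(\log m)^d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start from an arbitrarily large box $U$. Remove from it, one at a time, the sites of the outer boundary of $\Lambda$ and then those of $\Lambda$. Every $\mu_U$ encountered is low or high, and the last has $\mu_U[g]=g(\plus)$. By~\eqref{eq:onepin}, it suffices to show that $\Cov_{\mu_U}(g,\sigma_v)\le2m^{-2d}$ at each of these $O(m^d)$ steps. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:smallgrad}
\mu_U[\nabla_xg]\le C\sqrt\lambda\qquad\text{for all }x\in U\cap\Lambda.
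\end{equation}
Let $\eta,\eta'$ be independent samples of $\mu_U$. Suppose that a measure-preserving swap, on a set containing $v$ whenever $v\in D$, produces $(\zeta,\zeta')$. Then
\[
\Cov_{\mu_U}(g,\sigma_v)=\E[g(\eta)(\eta_v-\eta'_v)]=\tfrac12\E[(g(\eta)-g(\zeta))(\eta_v-\eta'_v)]\le\E|g(\eta)-g(\zeta)|.
\]
In both cases below we do nothing if $v\notin D$.

In case (ii), swap on the swap cluster of $v$. By~\eqref{eq:tail}, for $r=C\log m$ this cluster lies in $U\cap(v+\Lambda_r)$ except with probability $m^{-2d}$. When it does, $|g(\eta)-g(\zeta)|\le\sum_{S,x}\nabla_xg(\eta^S)$. Here $S$ ranges over the subsets of $U\cap(v+\Lambda_r)$, $x$ ranges over its sites in $\Lambda$, and $\eta^S$ is $\eta$ flipped on $S$. The law of $\eta^S$ is at most $e^{Cr^d}\mu_U$. By~\eqref{eq:smallgrad}, the sum has mean at most $e^{Cr^d}\sqrt\lambda\le m^{-2d}$.

In case (i), let $W_v$ be the connected component of $v$ in $D$, together with the finite components of its complement. This set is determined by $D$, and every edge of $\partial_eW_v$ has exactly one endpoint in $D$. So by~\eqref{eq:swap}, swapping on $W_v$ is a measure-preserving involution. Moreover each edge of $\partial_eW_v$ is cut in $\eta$ or in $\eta'$. In the Edwards--Sokal coupling cut edges are closed, and an edge is closed with conditional probability at most $2e^{-\beta}$ given all others. Hence $\PP(W_v=W)\le(4e^{-\beta})^{|\partial_eW|}$. There are at most $e^{C_dj}$ finite connected sets $W\ni v$ with connected complement and $|\partial_eW|=j$ (see, e.g.,~\cite{LM}). Put
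\begin{equation}\label{eq:ell}
\ell=\lceil100d\,\beta^{-1}\log(10m)\rceil .
\end{equation}
For large $\beta_0$, we get $|\partial_eW_v|\le\ell$ except with probability $m^{-2d}$.

Fix $W$ with $|\partial_eW|\le\ell$, and on $\{W_v=W\}$ swap its sites one at a time in lexicographic order. Each partial swap is injective. By~\eqref{eq:lex} and~\eqref{eq:swap}, it lowers the probability of the pair by a factor of at most $e^{\beta\ell}$. Therefore
\[
\E\big[\one\{W_v=W\}\,|g(\eta)-g(\zeta)|\big]\le e^{\beta\ell}\sum_{x\in U\cap\Lambda}\mu_U[\nabla_xg].
\]
The sum over the $e^{C_d\ell}$ choices of $W$ is at most $m^{C_d}\sqrt\lambda$, which suffices.
\end{proof}

\section{Polynomial mixing with plus boundary condition}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. Let $d\ge2$ and $\beta\ge\beta_0(d)$, take $\ell$ as in~\eqref{eq:ell}, and set
\[
M=10m,\qquad \eps=M^{-3d},\qquad R=M^{3d+1}.
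\]
For large $m$ we have $10\le\ell<m$ and $M^{100d}\le e^{\beta\ell}\le M^{101d}$.

\subsection{A helical interface}
Let $\GG$ be the graph on $\Z$ in which $i$ is joined to $i\pm M^j$ for $0\le j\le d-2$. Let $\HH$ be the Cartesian product of $\GG$ with the cycle $\Z/M\Z$. We write its sites as $(i,a)$ and call $a$ the \emph{row}. The map
\[
x\mapsto(x_1+Mx_2+\dots+M^{d-2}x_{d-1},\ x_d\bmod M)
\]
is a covering of $\HH$ by $\Z^d$, and every non-zero vector in its kernel has $\ell_\infty$ norm at least $M$. We use it to identify $\Lambda_{2m+1}$ with an induced subgraph of $\HH$, contained in $\{|i|\le M^{d-1}\}$.

Consider the countably many configurations on $\HH$ that equal $\sign(i)$ at all but finitely many sites. For $s\in\Z$, define a probability measure on them by
\[
\nu_s(\sigma)\propto\exp\Big(-\beta|\Cut(\sigma)|-\frac\eps2\sum_{(i,a)}\big(|i-s|-(i-s)\sigma_{(i,a)}\big)\Big).
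\]
Thus a spin opposite to $\sign(i-s)$ pays a penalty $\eps|i-s|$, which makes the weights summable. Let $\tau$ be the shift $(i,a)\mapsto(i+1,a)$. It carries $\nu_s$ to $\nu_{s+1}$. The main step in the proof is the following.

\begin{proposition}\label{prop:shift}
Let $g$ be a $[0,1]$-valued function of the spins in a set $\Delta\subset\HH$ of at most $M^d$ sites. For every $s\in\Z$,
\[
\big|\nu_{s+1}[g]-\nu_s[g]\big|\le M^{C_d}\sum_{v\in\Delta}\nu_s[|\nabla_vg|]+M^{-9d}.
\]
\end{proposition}

\subsection{A Peierls inequality by sorting translates}
The \emph{horizontal} edges $\{(i,a),(i+1,a)\}$ and the \emph{vertical} edges $\{(i,a),(i,a+1)\}$ form a square lattice on a cylinder. We draw contours on this cylinder, ignoring the other edges of $\HH$. Direct the dual of each cut edge so that the plus spin is on its right. At a dual vertex with four such edges, join the north edge to the east edge and the south edge to the west edge. This splits the directed edges into edge-disjoint closed \emph{contours}, which are simple once their corners are rounded. The continuation of a contour at a dual vertex depends only on the four surrounding spins. An \emph{arc} is a sequence of consecutive edges of a contour.

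For a finite set $S$ of directed dual edges, let $E_S$ be the event that all of them are present with their given directions. The \emph{rise} $h(S)$ is the number of upward edges of $S$ minus the number of downward edges.

\begin{lemma}\label{lem:peierls}
For all $S$ and $s$, we have $\nu_s(E_S)\le\exp\big(-\beta(|S|-|h(S)|)\big)$.
\end{lemma}
\begin{proof}
We may take $s=0$ and $E_S\neq\emptyset$. The event $E_S$ prescribes the pattern $(-,+)$ on $k_\uparrow$ horizontal edges, the pattern $(+,-)$ on $k_\downarrow$ horizontal edges, and one of these two patterns on each of $k_0$ vertical edges. Choose $b$ so that all these edges lie in $\{|i|<b\}$. Note that $|S|-|h(S)|=k_0+2\min(k_\uparrow,k_\downarrow)$.

Let $\Theta$ be the group of the $2M$ maps $(i,a)\mapsto(i,c\pm a)$, each of which preserves every $\nu_j$. Fix a large $J$. For $1\le j\le J$ and $\theta\in\Theta$, take any configuration $\sigma^{j,\theta}\in\tau^j\theta E_S$. List these in order of increasing $j$ and sort them. We compare $\prod_{j,\theta}\nu_j(\sigma^{j,\theta})$ before and after sorting.

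At each site, sorting gives the plus spins to the smallest values of $j$, so the total penalty does not increase. Suppose that an edge of $\HH$ shows $(-,+)$ in $x$ configurations and $(+,-)$ in $y$ configurations. After sorting it is cut in exactly $|x-y|$ of them, a saving of $2\min(x,y)\ge0$.

Now take the horizontal or the vertical edge starting at $(i,a)$, where $b<i\le J-b$. Each parallel prescribed edge is sent to it by exactly two of the maps $\tau^j\theta$, one with $\theta$ a rotation and one with $\theta$ a reflection. Different prescribed edges require different maps. For a horizontal edge both maps preserve the pattern, so $x\ge2k_\uparrow$ and $y\ge2k_\downarrow$. For a vertical edge they produce opposite patterns, so $x,y\ge k_0$. In total, sorting saves at least $2M(J-2b)(|S|-|h(S)|)$ cut edges.

Apply Theorem~\ref{thm:sort} with $f_{j,\theta}=\nu_j\one_{\tau^j\theta E_S}$ and with $g_{j,\theta}$ a constant multiple of $\nu_j$. We do so on the configurations that equal $\sign(i)$ outside a finite set, and then let that set grow. This yields
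\[
\nu_0(E_S)^{2MJ}\le\exp\big(-2\beta M(J-2b)(|S|-|h(S)|)\big).
\]
Letting $J\to\infty$ proves the lemma.
\end{proof}

\subsection{Typical configurations}
Call a configuration \emph{regular} if it equals $\sign(i)$ on $\{|i|\ge R\}$ and has exactly one contour $\gamma$ of length at least $\ell$, and if moreover $h(\gamma)=M$, $|\gamma|\le2M$, and every arc of $\gamma$ of length $\ell$ has rise at least $\ell/2$. We call $\gamma$ the \emph{interface}. Contours of length less than $\ell$ are called \emph{loops}. They are contractible, so they have rise zero.

\begin{lemma}\label{lem:regular}
A sample of $\nu_0$ is regular except with probability $M^{-10d}$.
\end{lemma}
\begin{proof}
The spin at $(i,a)$ is opposite to $\sign(i)$ with probability at most $Ce^{-\eps|i|}$. So the first requirement fails with probability at most $CM\eps^{-1}e^{-M}$. By Lemma~\ref{lem:peierls}, the probability that $\{|i|\le R\}$ contains an arc of length $\ell$ with $|h|<\ell/2$ is at most $C_dRM3^\ell e^{-\beta\ell/2}\le M^{-20d}$.

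Suppose that neither event occurs, and let $\gamma$ be a contour of length at least $\ell$. Sliding an arc of length $\ell$ by one edge changes its rise by at most $2$, so all such arcs of $\gamma$ have rises of the same sign. Summing over them gives $|h(\gamma)|\ge|\gamma|/2$. A simple closed curve winds around the cylinder at most once, so $|h(\gamma)|=M$ and $|\gamma|\le2M$.

The rises of all contours sum to $M$, since each row runs from $-1$ to $+1$. The configuration is therefore regular, unless it has two contours of rises $M$ and $-M$. Their union would have rise zero and length $L\in[2M,4M]$. By Lemma~\ref{lem:peierls}, this has probability at most $\sum_L(C_dRM)^2L3^Le^{-\beta L}\le e^{-M}$.
\end{proof}

Let $\gamma$ be an interface. In its periodic lift to the plane, an arc of length $L$ has rise at least $L/2-3\ell/2$. It follows that
\begin{equation}\label{eq:arc}
\text{the edges of $\gamma$ within $2\ell$ rows of any given row lie in one arc of length at most $12\ell$.}
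\end{equation}
Let $\cN(\gamma)$ be the set of sites within $\ell_\infty$ distance $2$ of $\gamma$ on the cylinder. It is connected, and it contains the four sites around each vertex of $\gamma$ and of $\tau\gamma$.

Consider two configurations $\eta,\eta'$, and label each of their loops by the configuration it belongs to. A \emph{chain} is a sequence of distinct labeled loops in which consecutive interiors are at distance at most $1$ in $\HH$. The interior of a loop $\Gamma$ has at most $|\Gamma|^2$ sites. Its first coordinates span an interval of at most $|\Gamma|$ integers, which we call its \emph{shadow}. Any two sites surrounded by loops of a chain of total length $L$ are within distance $L/2$ in $\HH$.

\begin{lemma}\label{lem:thin}
Let $(\eta,\eta')$ be any coupling of $\nu_0$ and $\nu_1$. Except with probability $3M^{-10d}$, the following hold.
\begin{enumerate}
\item Both $\eta$ and $\tau^{-1}\eta'$ are regular, and every chain has total length less than $\ell$.
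\item If $\eta$ and $\tau^{-1}\eta'$ have the same interface $\gamma$, then every connected component of $D\cup\cN(\gamma)$ in $\HH$ has at most $14\ell$ sites in each row.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a family of labeled loops of total length $L$ a \emph{bundle} if it has the following structure. There are a row $a$ and a connected set $P\subset\GG$ that meets $[-R-1,R+1]$ and has $|P|\le L+13\ell$. The family is partitioned into chains. The chains have distinct \emph{roots} in $P\times\{a\}$, and the first loop of each chain surrounds its root.

We count the bundles of a given length $L\ge\ell$. There are at most $RMe^{C_dL}$ choices of $a$, $P$ and the set of roots. There are at most $4^L$ choices of the lengths of the loops and of the places where chains end, and at most $8^L$ choices of shapes and labels. A first loop $\Gamma$ then has at most $|\Gamma|^2$ positions. A loop $\Gamma$ that follows $\Gamma'$ has at most $(2d+1)|\Gamma|^2|\Gamma'|^2$ positions. Altogether there are at most $RMe^{C_dL}$ bundles.

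In a given bundle, the loops with one of the two labels have total length at least $L/2$. If they occur, they are edge-disjoint and their union has rise zero. By Lemma~\ref{lem:peierls}, some bundle of length at least $\ell$ occurs with probability at most
\[
\sum_{L\ge\ell}RMe^{C_dL-\beta L/2}\le M^{-10d}.
\]
Assume that none occurs and that $\eta$ and $\tau^{-1}\eta'$ are regular. A single chain is a bundle, so (1) holds.

For (2), note that a spin is determined by the parity of the number of contour crossings to its left in its row. Outside $\cN(\gamma)$, the curves $\gamma$ and $\tau\gamma$ contribute equally to this number. So every site of $D\setminus\cN(\gamma)$ is surrounded by a loop. Fix a component $\mathcal K$ of $D\cup\cN(\gamma)$ and a row $a$ that meets it. Let $Z=\cN(\gamma)$ if $\mathcal K$ contains $\cN(\gamma)$. Otherwise let $Z$ consist of one site of $\mathcal K$ in row $a$. By~\eqref{eq:arc}, the sites of $Z$ within $\ell$ rows of $a$ have first coordinates in an interval $I_0$ of at most $13\ell$ integers.

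Let $x\in\mathcal K\setminus Z$ lie in row $a$. Follow a path in $\mathcal K$ from $x$ until just before it reaches $Z$, choose a loop around each site, and erase cycles from this sequence of loops. We get a chain whose first loop surrounds $x$ and whose last interior is within distance $1$ of $Z$. By (1), it reaches $Z$ within $\ell$ rows of $a$.

Go through these sites $x$ in turn. If $x$ is not surrounded by a loop already selected, select the loops of its chain, stopping just before the first one already selected. The shadows of all selected loops, together with $I_0$, form a connected subset of $\GG$. The selected loops thus form a bundle, so their total length is less than $\ell$. They therefore surround at most $\ell$ sites of row $a$. These include all sites of $\mathcal K\setminus Z$ in that row, and $Z$ has at most $13\ell$ sites there.
\end{proof}

\subsection{Translating the interface}
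We pass from $\nu_0$ to $\nu_1$ by swapping two samples that are independent given the shape of the interface. Conditioning on this shape has an exponential cost. The cost is recovered because the shape can be read off from either configuration of each intermediate pair.

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:shift}}]
By translation we may take $s=0$. Let $\cI(\sigma)$ be the interface of $\sigma$ if $\sigma$ is regular, and a dummy symbol otherwise. Draw $\eta\sim\nu_0$, then draw $\widetilde\eta\sim\nu_0(\,\cdot\mid\cI=\cI(\eta))$, and put $\eta'=\tau\widetilde\eta$. Then $\eta'\sim\nu_1$. Writing $w(\gamma)=\nu_0(\cI=\gamma)$, a pair with interface $\gamma$ has probability
\begin{equation}\label{eq:pair}
\nu_0(\eta)\,\nu_1(\eta')/w(\gamma).
\end{equation}

Say that a configuration $\sigma$ \emph{displays} an interface $\gamma$ if $\gamma$ can be divided into at most four arcs, each of one of three types. The arc has length at most $12\ell$; or it is an arc of a contour of $\sigma$; or its image under $\tau$ is an arc of a contour of $\sigma$. Given $\sigma$, such an arc is determined by its type, its first edge, its length and, for the first type, its shape. So every $\sigma$ displays at most $Q=M^{C_d}$ interfaces.

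Let $w'(\gamma)$ be the $\nu_1$-probability of displaying $\gamma$. Then $\sum_\gamma w'(\gamma)\le Q$. Hence, except with probability $M^{-10d}$, the interface $\gamma$ of a regular $\eta$ satisfies
\begin{equation}\label{eq:typical}
w'(\gamma)\le QM^{10d}\,w(\gamma).
\end{equation}
Let $\cG$ be the event that~\eqref{eq:typical} and the conclusions of Lemma~\ref{lem:thin} hold. Then $\PP(\cG^c)\le M^{-9d}$.

On $\cG$, list the sites of the component of $D\cup\cN(\gamma)$ containing $\cN(\gamma)$. Then list the other components that meet $\Delta$, one after another in a fixed order. Within a component, order the sites by row $a=0,\dots,M-1$, and then by $i$. The list depends only on $(\gamma,D)$, and it has at most $(M^d+1)14\ell M\le M^{d+2}$ entries. Let $S_j$ consist of its first $j$ entries, and let $(\zeta_j,\zeta'_j)$ be the result of swapping on $S_j$. Then $\zeta_0=\eta$, and the final $\zeta_j$ equals $\eta'$ on $\Delta$. We record three properties.

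First, for fixed $\gamma$ and $j$, the map $(\eta,\eta')\mapsto(\zeta_j,\zeta'_j)$ is injective, because swapping preserves $D$.

Second, an edge between $D\cap S_j$ and $D\setminus S_j$ lies in the current component, and has an endpoint in the current row or in row $0$. There are at most $56d\ell$ such edges. Each swapped site changes the total penalty by at most $\eps$, and $\eps M^{d+2}\le1$. By~\eqref{eq:swap},
\begin{equation}\label{eq:weights}
\nu_0(\eta)\,\nu_1(\eta')\le e^{112d\beta\ell+1}\nu_0(\zeta_j)\,\nu_1(\zeta'_j)\le M^{C_d}\nu_0(\zeta_j)\,\nu_1(\zeta'_j).
\end{equation}

Third, both $\zeta_j$ and $\zeta'_j$ display $\gamma$. Indeed, there is a row $a$ such that $\cN(\gamma)$ has been swapped in all rows below $a$ and in no row above $a$. Divide $\gamma$ at the endpoints of the two arcs given by~\eqref{eq:arc} for rows $0$ and $a$. Each piece either has length at most $12\ell$, or stays more than $2\ell$ rows away from rows $0$ and $a$. In the latter case, on the sites around the piece and around its image under $\tau$, one of $\zeta_j,\zeta'_j$ agrees with $\eta$ and the other agrees with $\eta'$. So the piece is of the second type for the former and of the third type for the latter.

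These properties and~\eqref{eq:pair}--\eqref{eq:weights} give, for every $\sigma$ and $j$,
\[
\PP(\cG,\ \zeta_j=\sigma)\le\sum_{\gamma}M^{C_d}\,\nu_0(\sigma)\,\frac{w'(\gamma)}{w(\gamma)}\le M^{C_d}Q^2M^{10d}\,\nu_0(\sigma),
\]
where the sum is over the interfaces that are displayed by $\sigma$ and satisfy~\eqref{eq:typical}. Since $|g(\zeta_{j+1})-g(\zeta_j)|\le\sum_{v\in\Delta}|\nabla_vg(\zeta_j)|$, summing over $j<M^{d+2}$ and adding $\PP(\cG^c)$ completes the proof.
\end{proof}

\subsection{Sweeping the box}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:gap}}]
Let $\lambda$ be the spectral gap of $\cL$. Since $\min_\sigma\mu_\Lambda(\sigma)\ge e^{-Cm^d}$, it suffices to show that $\lambda\ge m^{-C_d}$. We may assume that $\lambda$ is small enough for Lemma~\ref{lem:pin}(i).

There is an increasing eigenfunction $f$ with $\cL f=-\lambda f$, as observed in~\cite{Nac}. Indeed, increasing functions span all functions, so some increasing $F$ has a non-zero projection on this eigenspace. That projection is $\lim_{t\to\infty}e^{\lambda t}(e^{t\cL}F-\mu_\Lambda[F])$, which is increasing. As $f$ has mean zero, the function $g=(f-f(\minus))/(f(\plus)-f(\minus))$ is $\lambda$-slow. It has $g(\minus)=0$ and $g(\plus)=1$, so $\mu[g]\ge0.99$.

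Let $s_0=-M^d$ and $s_1=\lceil(d+2)\eps^{-1}\log M\rceil$. Under $\nu_{s_1}$, each spin in $\Lambda$ is $+1$ with probability at most $CM^{-d-2}$. Thus $\nu_{s_1}[g]=o(1)$.

We claim that $\nu_{s_0}[g]\ge\frac13$. The rotation $(i,a)\mapsto(2s_0-i,-a)$ followed by a spin flip preserves $\nu_{s_0}$, and maps contours to contours. By Lemmas~\ref{lem:regular} and~\ref{lem:thin}(1), translated by $s_0$, the following therefore holds with probability at least $\frac12-o(1)$: the interface lies in $\{i\le s_0+2M\}$, and all chains have length less than $\ell$. On this event $\Lambda_{2m+1}$ lies to the right of the interface, so each of its minus sites is surrounded by a loop. As $\ell<m$, no path of minus sites then joins $\Lambda_{m+1}$ to the complement of $\Lambda_{2m}$.

Reveal all spins outside $\Lambda_{2m}$, all minus sites joined to the outside by minus paths, and the neighbors of these sites. The unrevealed set $U$ has plus boundary condition and a non-negative field. With probability at least $\frac12-o(1)$ it contains $\Lambda$, and then the conditional mean of $g$ is at least $\mu_U[g]\ge\mu[g]\ge0.99$. This proves the claim.

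Finally, for $s_0\le s\le s_1$, let $\widetilde\nu_s$ be $\nu_s$ with the penalty removed at the sites of $\Lambda$ that have $i>s$. The removed penalties total at most $2\eps M^{2d}\le1$, so $\nu_s\le e\,\widetilde\nu_s$. The measure $\widetilde\nu_s$ has a non-positive field on $\Lambda$, so it is low. Its conditional probabilities on $\Lambda$ satisfy $p(1-p)\ge M^{-d-3}$. By Lemma~\ref{lem:compare}, $\nu_s[\nabla_vg]\le e(M^{d+3}\lambda)^{1/2}$ for all $v\in\Lambda$. Summing Proposition~\ref{prop:shift} over the at most $R$ values $s_0\le s<s_1$, we obtain
\[
\tfrac14\le\nu_{s_0}[g]-\nu_{s_1}[g]\le R\big(M^{C_d}\sqrt\lambda+M^{-9d}\big).
\]
Hence $\lambda\ge m^{-C_d}$.
\end{proof}

\section{Local mixing at all low temperatures}\label{sec:local}

In this section $d\ge3$ and $\beta>\beta_c(d)$. We deduce Theorem~\ref{thm:local} from an isoperimetric inequality for the infinite-volume measure. For an event $B$, let $\partial B$ be the set of configurations in $B$ that can leave $B$ by a single flip.

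\begin{proposition}\label{prop:iso}
There is $C_1=C_1(\beta,d)\ge1$ such that, if $B$ depends only on the spins in $\Lambda_m$ and $e^{-2m}\le\mu(B)\le\frac34$, then $\mu(\partial B)\ge e^{-C_1H_m}\mu(B)$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:local} given Proposition~\ref{prop:iso}}
Put $\lambda=e^{-3C_1H_m}$. We first transfer the proposition to the box.

\begin{lemma}\label{lem:conductance}
Let $B\subset\{\pm1\}^\Lambda$ have $\mu_\Lambda(B)\le\frac12$. Suppose that $B$ is increasing, or that $B$ is decreasing and $\mu_\Lambda(B)\ge e^{-m}$. Then $\cE(\one_B)\ge\frac\lambda{20}\mu_\Lambda(B)$.
\end{lemma}
\begin{proof}
Suppose not, and let $u=\lambda(\lambda-\cL)^{-1}\one_B=\int_0^\infty\lambda e^{-\lambda t}e^{t\cL}\one_B\,dt$. This function takes values in $[0,1]$ and is monotone in the same direction as $B$. It satisfies $|\cL u|=\lambda|u-\one_B|\le\lambda$ and $\mu_\Lambda[u]\le\frac12$. By the spectral theorem,
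\[
\mu_\Lambda[\one_B(1-u)]\le\cE(\one_B)/\lambda<\mu_\Lambda(B)/20.
\]
So $\mu_\Lambda(u>0.9)>\frac12\mu_\Lambda(B)$ by Markov's inequality. If $B$ is increasing, then $u$ is $\lambda$-slow and $u(\plus)>0.9$. This contradicts Lemma~\ref{lem:pin}(ii).

If $B$ is decreasing, then $1-u$ is $\lambda$-slow, and Lemma~\ref{lem:pin}(ii) gives $\mu[u]\le u(\plus)+0.01\le0.51$. The events $B_a=\{u>a\}$ are decreasing. Hence for $a\in[0.8,0.9]$,
\begin{equation}\label{eq:levels}
\tfrac12e^{-m}\le\mu_\Lambda(B_a)\le\mu(B_a)\le0.51/0.8<\tfrac34,
\end{equation}
and Proposition~\ref{prop:iso} applies to them. Let $\delta=1/(10m)$, take $a\in[0.8,0.9-\delta]$, and set $w=(u-a)_+$. On the one hand,
\[
\sum_{v\in\Lambda}\mu[|\nabla_vw|]\ge\int_a^{a+\delta}\mu(\partial B_b)\,db\ge\delta e^{-C_1H_m}\mu(B_{a+\delta}).
\]
On the other hand, $\mu$ is low, so $\cE_\mu(w)\le\lambda\mu(B_a)$ by Lemma~\ref{lem:compare}. Also $\mu(\nabla_vw\ne0)\le C\mu(B_a)$. By Cauchy--Schwarz, $\mu[|\nabla_vw|]\le C\sqrt\lambda\,\mu(B_a)$. Together these bounds give $\mu(B_{a+\delta})\le e^{-3}\mu(B_a)$. After $m$ iterations we find $\mu(B_{0.9})\le e^{-3m}$, contradicting~\eqref{eq:levels}.
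\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:local}}]
Let $f\ge0$ be increasing with $\mu_\Lambda[f]=1$, and let $c\le2$ be a median of $f$. Let $w$ be $(f-c)_+$ or $(c-f)_+$. The sets $\{w^2>b\}$ have measure at most $\frac12$. In the first case they are increasing. In the second they are decreasing, and empty for $b\ge4$. Lemma~\ref{lem:conductance} and Cauchy--Schwarz give
\[
\frac\lambda{20}\big(\mu_\Lambda[w^2]-4e^{-m}\big)\le\int_0^\infty\cE(\one\{w^2>b\})\,db
=\sum_v\mu_\Lambda\big[p_v(1-p_v)|\nabla_v(w^2)|\big]\le\sqrt{|\Lambda|\,\mu_\Lambda[w^2]\,\cE(w)}.
\]
Thus $\mu_\Lambda[w^2]\le T\cE(w)+8e^{-m}$, where $T=1600|\Lambda|\lambda^{-2}$. Adding the two cases,
\[
\Var_{\mu_\Lambda}(f)\le T\cE(f)+16e^{-m}.
\]
The density of $X^\plus_{\Lambda,t}$ with respect to $\mu_\Lambda$ is $f_t=e^{t\cL}\one_{\{\plus\}}/\mu_\Lambda(\plus)$, which is increasing. Since $\frac{d}{dt}\Var_{\mu_\Lambda}(f_t)=-2\cE(f_t)$, we get $\Var_{\mu_\Lambda}(f_t)\le e^{Cm^d-2t/T}+16e^{-m}$. The total variation distance is at most $\frac12\Var_{\mu_\Lambda}(f_t)^{1/2}$, and the theorem follows.
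\end{proof}

\subsection{Coarse graining}
From now on $\tau$ is the translation of $\Z^d$ by $e_1$. Let $\sigma,\sigma'$ be independent samples of $\mu$, and consider the swap clusters of the pair $(\eta,\eta')=(\sigma,\tau\sigma')$. The next lemma shows that these clusters are small, provided $\sigma$ and $\sigma'$ share a short description of their phases.

\begin{lemma}\label{lem:coarse}
There is a random variable $\Pi$, defined jointly with $\sigma\sim\mu$ and taking at most $e^{CH_m}$ values, and there is a number $V\le m^{3/2}$ with $V^{1-1/d}\log m\le CH_m$, such that the following holds. Let $(\sigma',\Pi')$ be an independent copy of $(\sigma,\Pi)$. Let $\cV$ be the event that every swap cluster of $(\sigma,\tau\sigma')$ meeting $\Lambda_m$ has at most $V$ sites. Then
\[
\PP(\Pi=\Pi',\ \cV^c)\le e^{-10m}.
\]
\end{lemma}
\begin{proof}
Let $k=10\lceil K\log m\rceil$ for a large constant $K$, and let $r=\lceil m^{1/(d^2-1)}\rceil$. Put $I=[-rm^2,rm^2)^d\cap\Z^d$ and $\Lambda^z_j=kz+\Lambda_j$. Construct $\sigma$ from $\omega\sim\phi$ and independent uniform signs $(\xi_x)$, giving each finite cluster the sign $\xi_x$ of its lexicographically first site $x$. Construct $\sigma'$ from $(\omega',\xi')$ in the same way.

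\emph{Good blocks.} Call $z\in I$ \emph{good} for $\omega$ if the restriction of $\omega$ to $\Lambda^z_k$ has the first property in (F4). In that case let $s_z$ be the spin of its crossing cluster; otherwise put $s_z=+1$. Neighboring good indices have equal signs. Indeed, the crossing cluster of one contains a path of diameter $k$ in the overlap of the two blocks, and this path belongs to the crossing cluster of the other.

For good $z$ and $s=\pm1$, define $\sigma^{z,s}$ on $\Lambda^z_k$ by giving the crossing cluster the spin $s$, and coloring the other clusters of the block by the rule above. This uses only the restriction of $(\omega,\xi)$ to the block. A non-crossing cluster that meets $\Lambda^z_{0.9k}$ is a whole cluster of $\omega$. Hence $\sigma=\sigma^{z,s_z}$ on $\Lambda^z_{0.9k}$.

\emph{Clean blocks.} Call $z$ \emph{clean} if it is good for both $\omega$ and $\omega'$ and if, for both values of $s$, the pair $(\sigma^{z,s},\tau(\sigma')^{z,s})$ has no path of active edges in $\Lambda^z_{0.8k}$ from $\Lambda^z_{k/2}$ to the boundary of $\Lambda^z_{0.8k}$. Here we use the same marks as for $(\sigma,\tau\sigma')$. By (F4), except with probability $Ce^{-k/C}$, the index $z$ is good for both and $s_z=s'_z=+1$. So by~\eqref{eq:tail}, the requirement for $s=+1$ fails with probability at most $Ce^{-k/C}$. Negating $\xi$ and $\xi'$ gives the same bound for $s=-1$.

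Cleanliness of $z$ depends only on the variables in $\Lambda^z_k$. By (F3) for $\omega$ and $\omega'$, any $j$ distinct indices that are congruent modulo $4$ are all unclean with probability at most $(Ce^{-k/C})^j$. Among any $m$ indices, at least $m/4^d$ are congruent. As $|I|\le m^{4d}$, for large $K$ we get
\begin{equation}\label{eq:unclean}
\PP(I\text{ contains at least $m$ unclean indices})\le m^{4dm}(Ce^{-k/C})^{m/4^d}\le e^{-10m}.
\end{equation}

\emph{Definition of $\Pi$.} Partition $I$ into cubes of side $r$. If at least $m$ indices are not good for $\omega$, let $\Pi$ be a dummy symbol. Otherwise let $\Pi$ record the majority value of $s_z$ in each cube, with ties resolved as $+1$. In the latter case at most $2dm$ pairs of neighboring indices are \emph{discordant}, meaning that their signs differ.

In a box with side lengths in $[r,2r]$, the minority sign occurs at most $C_dr$ times the number of discordant pairs; this is the $\ell_1$ Poincar\'e inequality for the grid. It has two consequences. First, at most $Crm$ indices disagree with the majority in their cube. Second, the union of two adjacent cubes with different majorities contains at least $r^{d-1}/C$ discordant pairs. So there are at most $Cm/r^{d-1}\le Cm^{d/(d+1)}$ such pairs of cubes. They determine $\Pi$ up to a global sign, and hence $\Pi$ takes at most $e^{CH_m}$ values.

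\emph{Size of the swap clusters.} Suppose that $\Pi=\Pi'$ and that fewer than $m$ indices are unclean. Then all but $Crm$ indices $z\in I$ are clean and have $s_z=s'_z$. For such $z$, every swap cluster that meets $\Lambda^z_{k/2}$ is contained in $\Lambda^z_{0.8k}$. The boxes $\Lambda^z_{k/2}$ with $z\in I$ cover $\Lambda_{m^2}$. So every swap cluster has at most $V=Crmk^d\le m^{3/2}$ sites in $\Lambda_{m^2}$. A cluster that meets $\Lambda_m$ is connected, and therefore cannot leave $\Lambda_{m^2}$. Thus $\cV$ holds. Since $(rm)^{1-1/d}\le Cm^{d/(d+1)}$, the lemma follows from~\eqref{eq:unclean}.
\end{proof}

\subsection{Translating a droplet}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:iso}}]
We first show that $B$ is far from translation invariant. Let $B'=\{\sigma:\tau^{m^2}\sigma\in B\}$. For independent samples $\eta,\eta'$ of $\mu$,
\[
\Cov_\mu(\one_B,\one_{B'})=\E\big[(\one_B(\eta)-\one_B(\eta'))\one_{B'}(\eta)\big].
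\]
Swapping on all swap clusters that meet $\Lambda_m$ negates the integrand, unless one of them reaches the support of $B'$. By~\eqref{eq:tail}, the covariance is at most $Cm^de^{-m^2/C}$. Hence $\mu(B\setminus B')\ge\mu(B)/5$. By a union bound over the $m^2$ unit translations, the event $E=\{\sigma\in B,\ \tau\sigma\notin B\}$ satisfies $\mu(E)\ge\mu(B)/(5m^2)$.

Take $(\sigma,\Pi)$ and $(\sigma',\Pi')$ as in Lemma~\ref{lem:coarse}. By Cauchy--Schwarz, $\PP(\sigma,\sigma'\in E,\ \Pi=\Pi')\ge e^{-CH_m}\mu(E)^2$. Since $\mu(B)\ge e^{-2m}$, the pair $(\eta,\eta')=(\sigma,\tau\sigma')$ satisfies
\begin{equation}\label{eq:lower}
\PP\big(\eta\in B,\ \eta'\in\tau B\setminus B,\ \cV\big)\ge e^{-CH_m}\mu(B)^2.
\end{equation}

On $\cV$, list the sites of the swap clusters that meet $\Lambda_m$, cluster by cluster, ordering each cluster as in Lemma~\ref{lem:cutwidth}. Make these choices depend only on $(D,\alpha)$. Let $S_j$ consist of the first $j$ sites, for $j\le|\Lambda_m|V$, and let $(\zeta_j,\zeta'_j)$ be the result of swapping on $S_j$. Let $F_j$ be the set of active edges with exactly one endpoint in $S_j$. Then $|F_j|\le CV^{1-1/d}$, and $F_j$ lies in $\Lambda_{m^2}$.

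Condition on the spins outside $\Lambda_{m^2+1}$, so that the weights of Section~\ref{subsec:swap} apply. The triple $(\zeta_j,\zeta'_j,\alpha\setminus F_j)$ is a possible triple, and its weight is at least $e^{-2\beta|F_j|}$ times that of $(\eta,\eta',\alpha)$. Together with $F_j$ it determines $(D,\alpha)$, hence $S_j$, and hence $(\eta,\eta')$. There are at most $\exp(CV^{1-1/d}\log m)\le e^{CH_m}$ possibilities for $F_j$. So for each $j$ and each set $\mathcal A$ of pairs of configurations,
\begin{equation}\label{eq:congestion}
\PP\big(\cV,\ (\zeta_j,\zeta'_j)\in\mathcal A\big)\le e^{CH_m}(\mu\otimes\mu)(\mathcal A).
\end{equation}

On the event in~\eqref{eq:lower}, the sequence $(\zeta_j,\zeta'_j)$ starts in $B\times\tau B$. It ends outside this set, because the final $\zeta_j$ equals $\eta'$ on $\Lambda_m$. Just before it first leaves, it lies in
\[
\mathcal A=(\partial B\times\tau B)\cup(B\times\tau\partial B).
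\]
By translation invariance, $(\mu\otimes\mu)(\mathcal A)\le2\mu(B)\mu(\partial B)$. Summing~\eqref{eq:congestion} over $j$ and comparing with~\eqref{eq:lower} gives $\mu(B)^2\le e^{CH_m}\mu(B)\mu(\partial B)$, as required.
\end{proof}

\end{document}
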